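# The approximate degree of k-distinctness

Claude

*Autonomous unpublished manuscript*

## Abstract

For every fixed $k\ge2$, we prove that $k$-distinctness on $N$ symbols has approximate degree $\Theta\big(N^{3/4-1/(4(2^k-1))}\big)$. The best previous lower bounds were $\Omega(N^{2/3})$ for $k=3$ and $\tilde\Omega(N^{3/4-1/(4k)})$ for $k\ge4$. The tight exponent was known only for quantum query complexity.

The result is a case of one lower bound for $k$-fold collision problems that covers large, constant and vanishing error. It extends the Collision and Element Distinctness bounds of Bun and Thaler from pairs to $k$-tuples, and removes a logarithm from the latter. We also show that Sherstov's approximating polynomials for $k$-distinctness are optimal simultaneously in input length, alphabet size and error.

## 1. Introduction

Inputs are strings $x\in[R]^N$, and polynomials are in the indicator variables $[x_i=j]$. Let $\phi$ be a partial function with values $\pm1$. Its approximate degree $\deg_\varepsilon(\phi)$ is the least degree of a real polynomial $p$ with $|p-\phi|\le\varepsilon$ on the domain of $\phi$ and $|p|\le1+\varepsilon$ on all inputs. Lower bounds in this encoding also hold in the binary encoding.

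The function $\mathrm{DIST}^k_{N,R}$ equals $+1$ if every symbol occurs fewer than $k$ times, and $-1$ otherwise. The promise problem $\mathrm{Col}^{k,t}_{N,R}$ has the same $+1$ inputs. Its $-1$ inputs are those in which at least $t$ symbols occur exactly $k$ times and no symbol occurs more often.

All constants may depend on $k$ and on nothing else, unless stated otherwise. Put
$$\beta=\frac{2^{k-2}}{2^k-1},\qquad\text{so that}\qquad 1-\beta=\frac34-\frac1{4(2^k-1)}.$$

### Previous results

**Pairs.** Aaronson and Shi [1], with the small-range extensions [2, 11], proved the bounds $\Omega(N^{1/3})$ for Collision and $\Omega(N^{2/3})$ for Element Distinctness ($\mathrm{DIST}^2$). Bun and Thaler [10] constructed dual polynomials for both problems. At error $1-\delta$ these give $\Omega(\delta^{1/3}N^{1/3})$ and $\Omega\big((\delta/\log(1/\delta))^{1/3}N^{2/3}\big)$. Sherstov and Thaler [16] settled Element Distinctness for vanishing error. They also showed how to amplify constant-error bounds for $\mathrm{DIST}^k$ to vanishing error.

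**Upper bounds.** Belovs [5] gave a quantum algorithm for $\mathrm{DIST}^k$ with $O(N^{1-\beta})$ queries. Sherstov [15] constructed polynomials of error $\varepsilon\le 1/3$ and degree
$$O\Big(\sqrt N\,\min\{N,R\}^{1/2-\beta}\ln^\beta(1/\varepsilon)+\sqrt{N\ln(1/\varepsilon)}\Big).\tag{1}$$
This is Theorem 1.1 of [15] in its general-error form. It holds even when entries may be blank.

**Degree lower bounds for $k\ge3$.** Bun, Kothari and Thaler [9] proved $\tilde\Omega(N^{3/4-1/(2k)})$, and Mande, Thaler and Zhu [13] proved $\tilde\Omega(N^{3/4-1/(4k)})$. For testing $k$-collision-freeness, Apers, Magniez, Sen and Szabó [4] obtained $\tilde\Omega(N^{1/2-1/(2k)})$ using dual polynomials.

**Quantum lower bounds.** In 2026, Belovs [6] proved the tight query bound $\Omega(N^{1-\beta})$ for $k$-distinctness. Ambainis, Kokainis and Vihrovs [3] gave an elementary proof that covers $R\ge N$. See [12, 14] for search versions and [17] for testing. Query lower bounds do not imply degree lower bounds. For example, the related Surjectivity function has quantum query complexity $\Theta(N)$ but approximate degree $O(N^{3/4})$; see [15].

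### New results

**Theorem 1.** For every $k\ge2$ there are $c,\gamma>0$ such that the following holds. If $R\ge N$, $1\le t\le\gamma N$, and $\varepsilon=e^{-L}$ with $0<L\le N$, then
$$\deg_\varepsilon\big(\mathrm{Col}^{k,t}_{N,R}\big)\ \ge\ c\,N^{1-\beta}\left(\frac{L(1+L)}{t+L}\right)^{\beta}.$$

Since $\mathrm{Col}^{k,1}$ is a restriction of $\mathrm{DIST}^k$, Theorem 1 and (1) give the following.

**Corollary 2.** Fix $k\ge2$. Let $N$ be large, $R\ge N$, and $0<\delta\le2/3$.

- (a) For $e^{-N}\le\varepsilon\le1/3$, $\ \deg_\varepsilon(\mathrm{DIST}^k_{N,R})=\Theta\big(N^{1-\beta}\ln^\beta(1/\varepsilon)\big)$.
- (b) $\deg_{1-\delta}(\mathrm{DIST}^k_{N,R})=\Omega(\delta^\beta N^{1-\beta})$.
- (c) For $t=\lfloor\gamma N\rfloor$, $\ \deg_{1-\delta}(\mathrm{Col}^{k,t}_{N,R})=\Omega\big(\delta^\beta N^{1/2-1/(2(2^k-1))}\big)$.

The lower-bound exponents for $\deg_{1/3}(\mathrm{DIST}^k)$ compare as follows.

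| $k$ | 3 | 4 | 5 |
|---|---|---|---|
| previous [1, 13] | $2/3$ | $11/16$ | $7/10$ |
| this paper (tight) | $5/7$ | $11/15$ | $23/31$ |

For $k=2$, part (b) removes the logarithm from the Element Distinctness bound of [10]. Part (c) is a $k$-fold analogue of the Collision bound of [10], which treats $k=2$ and $t=N/2$.

Let $\mathrm{DIST}^{k,\bot}_{N,R}$ be $k$-distinctness on $([R]\cup\{\bot\})^N$, where the blank symbol $\bot$ is not counted.

**Theorem 3.** Fix $k\ge2$. For all $N\ge2k$, $R\ge1$ and $e^{-N}\le\varepsilon\le1/3$, the upper bound (1) on $\deg_\varepsilon(\mathrm{DIST}^{k,\bot}_{N,R})$ is tight up to a constant factor.

We do not claim tightness for $\delta\to0$ or for growing $t$. Our bounds yield dual polynomials by linear programming duality, but not in closed form.

### Method

We plant a block of $k$ equal symbols in a background containing linearly many blocks of each smaller size, and take the $k$-th finite difference in the size of the planted block. We show that, in this direction, a bounded polynomial of degree $d$ behaves as if its degree were $D_k$. Here $D_1=d$ and $D_{k+1}\approx d\sqrt{D_k/N}$.

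The background, the recursion and $k$-th differences appear in the quantum literature [3, 5, 6, 12]. The lower bounds there follow the state of an algorithm from query to query, and a polynomial has no such state.

We derive the recursion by complex analysis instead. Derivative bounds at level $k$ give a growth bound at complex parameters. A rank-one perturbation gives a two-parameter family that consists of probability distributions when both parameters are nonnegative, and contains the level-$(k+1)$ direction on its antidiagonal. The two-constants theorem then gives derivative bounds at level $k+1$.

## 2. Two standard analytic lemmas

**Lemma 4.** Let $Q$ be a complex polynomial in $s$ variables of total degree at most $d$, where $d\ge 1$. Suppose $|Q|\le1$ on $[0,\ell]^s$.

- (a) If $z\in\mathbb C^s$ and $\max_i|z_i|\le r$, then $|Q(z)|\le\exp(2d\sqrt{r/\ell})$.
- (b) On $[0,\ell]^s$ we have $|\partial_1\cdots\partial_sQ|\le\big(15d^2/(\ell s^2)\big)^s$.

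*Proof.* (a) Write $z_i=\ell\sin^2(\varphi_i/2)$. Since $|\sin w|\ge|\operatorname{Im}w|$, we have $|\operatorname{Im}\varphi_i|\le2\sqrt{r/\ell}$.

Replace $\varphi$ by $\operatorname{Re}\varphi+w\operatorname{Im}\varphi$. As a function of $w$, $Q$ becomes an exponential sum with real frequencies of absolute value at most $2d\sqrt{r/\ell}$. It is bounded by $1$ for real $w$. The Phragmén–Lindelöf principle gives the claim at $w=\mathrm i$.

(b) Each point of $[0,\ell]^s$ is a corner of a subcube of side $\ell/2$. Apply (a) to that subcube, after reflections, with $r=\ell s^2/(2d^2)$. Cauchy's estimate bounds the derivative by $e^{2s}r^{-s}$, and $2e^2<15$. ∎

**Lemma 5 (two constants).** Let $a>0$, $M\ge0$ and $j\in\{1,2\}$. Let $G$ be holomorphic near the closed unit polydisc in $\mathbb C^j$. Suppose $|G|\le ae^M$ on the polydisc and $|G|\le a$ on $[0,1]^j$. Then, on the polydisc,
$$|G(z)|\le a\exp\Big(2M\sum_{i\le j}\sqrt{|z_i|}\Big).$$

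*Proof.* Let $j=1$. The function
$$\omega(w)=\frac2\pi\arg\frac{1+w}{1-w}=\frac2\pi\arctan\frac{2\operatorname{Im}w}{1-|w|^2}$$
is bounded and harmonic on the upper half-disc. It equals $0$ on the diameter and $1$ on the arc. Also $\omega(w)\le\frac4\pi\arctan|w|\le2|w|$. The maximum principle gives $\ln|G(w^2)/a|\le M\omega(w)$, which proves the claim.

For $j=2$, apply this first in $z_1$ with $z_2\in[0,1]$, and then in $z_2$. ∎

## 3. Operators on partitions

Fix an integer $d\ge1$ and a real number $n\ge d$.

A *partition* $f$ is a finite multiset of positive integers, called its parts. Its size $|f|$ is their sum. For $j\ge1$ let $P_j(f)=\sum_if_i^j$. Let $\mathcal P_d$ be the complex span of the products $P_{j_1}\cdots P_{j_r}$ with $j_1+\dots+j_r\le d$, including the empty product.

**Lemma 6 (symmetrization, after Ambainis [2]).** Let $p$ be a real polynomial of degree at most $d$ on $[R]^N$, with $R\ge N$. There is a real $F\in\mathcal P_d$ with the following property. For $|f|\le N$, the value $F(f)$ is the average of $p$ over the strings whose nonzero symbol frequencies are the parts of $f$ together with $N-|f|$ ones.

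*Proof.* Consider a monomial that prescribes symbol $j$ at $m_j$ positions, with all positions distinct and $m=\sum m_j\le d$. Its average over strings with frequencies $y_1,\dots,y_R$ is $\prod_jy_j^{\underline{m_j}}/N^{\underline m}$, where underlines denote falling factorials.

Averaging over permutations of the symbols gives a symmetric polynomial of degree at most $d$ in the frequencies, hence an element of $\mathcal P_d$. Padding with ones is the substitution $P_j\mapsto P_j+N-P_1$, which preserves $\mathcal P_d$. ∎

### A seminorm

Define commuting operators on the finite-dimensional space $\mathcal P_d$ by
$$(S_jF)(f)=F(f\cup\{j\}),\qquad S_0=I,\qquad S_f=\prod_iS_{f_i}.$$
All operators below lie in the commutative algebra that these generate. For $M\ge d$ put
$$\|T\|_M=\sup\big\{|(TF)(\varnothing)|:\ F\in\mathcal P_d,\ |F(f)|\le1\text{ whenever }|f|\le M\big\}.$$
This seminorm is finite by Lemma 7(a) below, and it is nonincreasing in $M$. Moreover,
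$$\|TT'\|_{M+M'}\le\|T\|_M\,\|T'\|_{M'}.\tag{2}$$
Indeed, suppose $|F|\le1$ up to size $M+M'$, and let $|f|\le M$. Then $|(T'F)(f)|=|(T'S_fF)(\varnothing)|\le\|T'\|_{M'}$. Now apply $T$ to $T'F$.

Lemmas 4 and 5 and Cauchy's estimate apply to operator-valued functions in this seminorm, by treating each $F$ separately.

**Lemma 7.**

- (a) Let $M\ge d$ and $F\in\mathcal P_d$, with $|F|\le1$ up to size $M$. Then $|F(f)|\le e^{4d|f|/M}$ for every $f$.
- (b) If a random partition $\mathbf f$ satisfies $\mathbb E\,e^{d|\mathbf f|/n}\le e^{Kd}$, then $\|\mathbb E\,S_{\mathbf f}\|_{(K+4)n}\le2$.
- (c) If $\lambda_j\ge0$ and $\sum_{j\ge1}\lambda_j(e^{jd/n}-1)\le Kd$, then $\big\|\exp\big(\sum_j\lambda_j(S_j-I)\big)\big\|_{(K+4)n}\le2$.

We call the $\lambda_j$ in (c) *rates*. The matrix entries of $S_f$ grow polynomially in $|f|$, so the expectations and series above converge absolutely.

*Proof.* (a) Let $m=|f|>M$, and split $m$ points into blocks according to $f$. The value of $F$ on the partition induced on a subset of the points is a polynomial of degree at most $d$ in the indicator vector of that subset.

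Its average over subsets of size $i$ is therefore a polynomial $q(i)$ of degree at most $d$. We have $q(m)=F(f)$, and $|q(i)|\le1$ for integers $0\le i\le M$. Interpolate at $0,h,\dots,dh$, where $h=\lfloor M/d\rfloor\ge M/(2d)$. This gives
$$|q(m)|\le\sum_{i=0}^d\frac{(m/h)^d}{i!\,(d-i)!}=\frac{(2m/h)^d}{d!}\le e^{4dm/M}.$$

(b) Let $M=(K+4)n$, and suppose $|F|\le1$ up to size $M$. For $|f|>M$, part (a) gives $|F(f)|\le e^{4d|f|/M}\le e^{d|f|/n-Kd}$. Hence $\mathbb E|F(\mathbf f)|\le2$.

(c) Apply (b) to the partition whose numbers of parts of size $j$ are independent Poisson variables with means $\lambda_j$. ∎

### Differences and the background

For $k\ge0$ define
$$\Delta_k=\sum_{j=0}^k(-1)^{k-j}\binom kjS_j,\qquad E_k(\theta)=\sum_{m\ge k}\frac{\theta^{m-k}}{m!}\Delta_m.$$
The operator $S_{j_1}\cdots S_{j_s}$ is a polynomial of total degree at most $d$ in $(j_1,\dots,j_s)$. Hence $\Delta_{m_1}\cdots\Delta_{m_s}=0$ whenever $\sum m_i>d$. It follows that **$\prod_{i\le s}E_k(\theta_i)$ is a polynomial of total degree at most $d$ in $\theta$**. Also,
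$$E_k(0)=\frac{\Delta_k}{k!},\qquad E_{k+1}(\theta)=\frac{E_k(\theta)-E_k(0)}\theta,\qquad E_0(\theta)=\sum_{j\ge0}\frac{e^{-\theta}\theta^j}{j!}S_j.\tag{3}$$
The last identity follows from Newton's formula $S_j=\sum_m\binom jm\Delta_m$.

Now let $k\ge1$ and $\theta\ge0$. Subtract the first $k$ Taylor terms from $E_0(\theta)$ and divide by $\theta^k$. This gives $E_k(\theta)=\sum_{j\ge0}a_j(\theta)S_j$, where
$$a_j(\theta)=\frac{\theta^{j-k}}{j!}\Big(e^{-\theta}-\sum_{0\le i<k-j}\frac{(-\theta)^i}{i!}\Big),$$
with limits taken at $\theta=0$. These coefficients sum to zero. Using Taylor's theorem for $j<k$, we obtain
$$E_k(\theta)=\sum_{j\ge1}a_j(\theta)(S_j-I),\qquad |a_j(\theta)|\le1\ \ (j<k),\qquad a_j(\theta)=\frac{e^{-\theta}\theta^{j-k}}{j!}\ \ (j\ge k).\tag{4}$$

Only parts smaller than $k$ can have negative rates in (4). These rates are absorbed by the *background*
$$B_k=e^{nH_k},\qquad H_k=\sum_{j=1}^{k-1}(S_j-I).$$

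**Lemma 8.** For integers $k,b\ge1$ there is $K=K(k,b)$ with the following property. If $0\le\eta\le1$ and $X$ is a convex combination of operators $E_k(\theta)$ with $0\le\theta\le n/d$, then
$$\|B_k^b\,e^{\eta nX}\|_{Kn}\le2.$$

*Proof.* By (4), the operator has nonnegative rates, and those with $j<k$ are at most $(b+1)n$. Put $x=d/n\le1$ and use $e^{jx}-1\le jxe^{jx}$.

The terms with $j<k$ contribute $O_{k,b}(d)$ to the sum in Lemma 7(c). For the other terms,
$$n\sum_{j\ge k}a_j(\theta)(e^{jx}-1)\le d\sum_{j\ge k}\frac{e^{-\theta}\theta^{j-k}}{(j-k)!}e^{jx}=d\,e^{kx+\theta(e^x-1)}\le e^{k+2}d.$$
So Lemma 7(c) applies. ∎

## 4. A Markov inequality for k-fold collisions

Put
$$D_k=d\,(d/n)^{1-2^{1-k}},\qquad W_k(s)=\frac{D_k^2}{s}+s\min\{1,D_k^2\}.$$
Then $D_1=d$, $\ D_{k+1}^2=D_kd^2/n$, and $D_{k+1}\le D_k$.

**Proposition 9.** For every $k\ge1$ there are an integer $b\ge1$ and a constant $C\ge1$ such that, for all $n\ge d\ge1$, all $s\ge1$ and all $\theta\in[0,n/s]^s$,
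$$\Big\|B_k^b\prod_{i=1}^s\big(nE_k(\theta_i)\big)\Big\|_{Cn}\le\big(CW_k(s)\big)^s.\tag{5}$$

*Proof.* We begin with two observations.

*Observation (i).* Suppose $\|T\prod_iE_k(\theta_i)\|_M\le V$ on $[0,n/s]^s$, where $k\ge0$. Then, on the same cube,
$$\Big\|T\prod_iE_{k+1}(\theta_i)\Big\|_M\le V\Big(\frac{15d^2}{ns}\Big)^s.$$
Indeed, by (3) the new product is the average of $\partial_1\cdots\partial_s\prod_iE_k$ over the box $\prod_i[0,\theta_i]$. So Lemma 4(b) applies.

*Observation (ii).* Let $k\ge1$ and $T=B_k^a\,e^{\eta nE_k(0)}$, with $0\le a\le2b$ and $0\le\eta\le1$. By (4), $B_{k+1}^{2b+1}=TT'$, where $T'$ has rates in $[0,(2b+2)n]$ supported on $j\le k$. Lemma 7(c) gives $\|T'\|_{O(n)}\le2$. By (2), it therefore suffices to prove the bound at level $k+1$ with any such $T$ in place of the background.

**Base case.** By (3), $\prod_iE_0(\theta_i)=\mathbb E\,S_{\mathbf f}$, where $|\mathbf f|$ is Poisson with mean $\sum\theta_i\le n$. Hence $\mathbb E\,e^{d|\mathbf f|/n}\le e^{2d}$, and Lemma 7(b) gives $\|\prod_iE_0(\theta_i)\|_{6n}\le2$. Observation (i) now gives
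$$\Big\|\prod_i nE_1(\theta_i)\Big\|_{6n}\le2(15d^2/s)^s.$$
Since $B_1=I$, this proves (5) for $k=1$.

**Inductive step.** Assume (5) for $k$. Write $B=B_k^b$ and $D=D_k$. Enlarge $C$ so that Lemma 8 holds with $K=C$. An unmarked seminorm means $\|\cdot\|_{Cn}$.

If $D<1$, then $W_k(s)\le2sD^2$, and observation (i) gives
$$\Big\|B\prod_inE_{k+1}(\theta_i)\Big\|\le(30CD^2d^2/n)^s\le(30CD_{k+1}^2)^s\le\big(30CW_{k+1}(s)\big)^s.$$
Observation (ii) finishes this case.

From now on assume $D\ge1$. Set
$$\Lambda=\frac{nD}{d^2}=(n/d)^{2^{1-k}}\in[1,n/d].$$
We have $D^2/\Lambda=D_{k+1}^2$ and $1/\Lambda\le\min\{1,D_{k+1}^2\}$. Therefore
$$W_k(s)/\Lambda\le W_{k+1}(s).\tag{6}$$

**Step 1: growth at complex parameters.** Since $1+x^2\le e^x$ for $x\ge0$,
$$W_k(s)^s=s^s(1+D^2/s^2)^s\le s!\,e^{s+D}.$$
Apply Lemma 4(a) to (5), with $\ell=n/s$ and $r=\Lambda$. The growth factor is $e^{2\sqrt{Ds}}\le e^{D+s}$. Thus, for complex $\zeta_i$ with $|\zeta_i|\le\Lambda$,
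$$\Big\|B\prod_{i=1}^snE_k(\zeta_i)\Big\|\le s!\,(e^2C)^se^{2D}.$$

Put $\eta=1/(4e^2C)$. Suppose $X=\int E_k\,d\mu$, where $\mu$ is a complex measure on $\{|\zeta|\le\Lambda\}$ of total variation at most $2$. Expand the exponential, and use $\|B\|\le2$ from Lemma 8. This gives
$$\|Be^{\eta nX}\|\le2+\sum_{s\ge1}2^{-s}e^{2D}\le2e^{3D}.\tag{7}$$

**Step 2: a two-parameter family.** Let $Y=\sum_iq_iE_{k+1}(\theta_i)$ be any finite convex combination with $\theta_i\in(0,\Lambda/2]$. Put
$$h(\zeta)=\sum_i\frac{q_i}{\zeta-\theta_i}.$$
For complex $y,z$ with $|y|,|z|\le\Lambda/8$, define
$$X(y,z)=E_k(0)+\frac1{2\pi\mathrm i}\oint_{|\zeta|=\Lambda}\frac{y\,h(\zeta)}{1-(y+z)h(\zeta)}\,E_{k+1}(\zeta)\,d\zeta.$$
On the contour, $|h|\le2/\Lambda$. So the denominator has modulus at least $1/2$, and the fraction has modulus at most $1/2$. In particular, $X$ is holomorphic near the closed bidisc. It has three properties.

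**(A)** $X(y,z)$ satisfies (7).

Substitute $E_{k+1}(\zeta)=(E_k(\zeta)-E_k(0))/\zeta$. This writes $X(y,z)$ as $\int E_k\,d\mu$ with total variation at most $1+\frac12+\frac12$.

**(B)** $X(y,-y)=E_k(0)+yY$.

This follows from the residue theorem.

**(C)** If $y,z\in[0,\Lambda/8]$, then $X(y,z)$ is a convex combination of operators $E_k(\tau)$ with $\tau\in[0,\Lambda]$.

To see this, put $\sigma=y+z$ and let $v$ be the unit vector $(\sqrt{q_i})_i$. The symmetric matrix $A=\operatorname{diag}(\theta_i)+\sigma vv^{\mathsf T}$ has eigenvalues $\tau_j\in(0,3\Lambda/4]$. The Sherman–Morrison formula and the spectral theorem give
$$\frac{h(\zeta)}{1-\sigma h(\zeta)}=v^{\mathsf T}(\zeta-A)^{-1}v=\sum_j\frac{w_j}{\zeta-\tau_j},\qquad w_j\ge0.$$
Evaluate at $\zeta=0$, and write $h_0=-h(0)>0$. Since $y\le\sigma$,
$$\sum_j\frac{yw_j}{\tau_j}=\frac{yh_0}{1+\sigma h_0}\le1.$$
By the residue theorem and (3),
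$$X(y,z)=\Big(1-\sum_j\frac{yw_j}{\tau_j}\Big)E_k(0)+\sum_j\frac{yw_j}{\tau_j}E_k(\tau_j).$$
This proves (C).

**Step 3: small parameters.** By (A), $\|Be^{\eta nX(y,z)}\|\le2e^{3D}$ on the bidisc. By (C) and Lemma 8, the same seminorm is at most $2$ when $y,z\ge0$.

Put $B'=Be^{\eta nE_k(0)}$. Lemma 5 and (B) give
$$\|B'e^{y\eta nY}\|\le2e^{12D\sqrt\rho}\qquad\text{for }|y|=\rho\Lambda/8,\quad 0<\rho\le1.$$
Given $s\ge1$, take $\rho=\min\{1,s^2/D^2\}$. Then $D\sqrt\rho\le s$ and $s/\rho\le W_k(s)$. Cauchy's estimate for the coefficient of $y^s$, followed by (6), gives
$$\|B'(nY)^s\|\le2\,s!\,e^{12s}\Big(\frac8{\eta\rho\Lambda}\Big)^s\le\big(C_1W_{k+1}(s)\big)^s,\qquad C_1=\frac{16e^{12}}\eta.$$

For commuting $Z_1,\dots,Z_s$ we have the polarization identity
$$s!\prod_iZ_i=\sum_{J\subseteq[s]}(-1)^{s-|J|}\Big(\sum_{i\in J}Z_i\Big)^s.$$
Take $Z_i=nE_{k+1}(\theta_i)$. Each nonempty inner sum equals $|J|\,nY$ for a convex combination $Y$ as in Step 2. Since $2^ss^s/s!\le(2e)^s$, we get
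$$\Big\|B'\prod_{i=1}^snE_{k+1}(\theta_i)\Big\|\le\big(2eC_1W_{k+1}(s)\big)^s\qquad\text{if all }\theta_i\in[0,\Lambda/2].\tag{8}$$
The endpoint $\theta_i=0$ follows by continuity.

**Step 4: large and mixed parameters.** Suppose all $\theta_i\in(\Lambda/2,n/s]$. Expand each factor as $E_{k+1}(\theta_i)=(E_k(\theta_i)-E_k(0))/\theta_i$, and apply (5) to the $2^s$ resulting terms. With (6), this gives
$$\Big\|B\prod_{i=1}^snE_{k+1}(\theta_i)\Big\|\le\big(4CW_k(s)/\Lambda\big)^s\le\big(4CW_{k+1}(s)\big)^s.\tag{9}$$

A general $\theta\in[0,n/s]^s$ has $s_1$ coordinates that are at most $\Lambda/2$ and $s_2=s-s_1$ larger ones. The larger ones are at most $n/s\le n/s_2$. Apply (8) to the first group and (9) to the second, omitting a group if it is empty. Multiply the two bounds using (2).

We have $W_{k+1}(s_j)\le(s/s_j)W_{k+1}(s)$ and $(s/s_1)^{s_1}(s/s_2)^{s_2}\le2^s$. Hence
$$\Big\|T\prod_{i=1}^snE_{k+1}(\theta_i)\Big\|_{2Cn}\le\big(C_2W_{k+1}(s)\big)^s$$
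for a constant $C_2$ and some $T\in\{B,B',BB'\}$. Observation (ii) completes the induction. ∎

## 5. Proof of Theorem 1

Fix $k\ge2$ and let $B=B_k^b$. Set $\theta=0$ in Proposition 9 and enlarge $C$. This gives
$$\|B\Delta_k^s\|_{Cn}\le\big(CW_k(s)/n\big)^s\qquad(s\ge1).\tag{10}$$
Write $\Delta_k=S_k-U$, where
$$U=I+\sum_{j=1}^{k-1}u_j(S_j-I),\qquad u_j=(-1)^{k-1-j}\binom kj.$$
The operator $U$ involves only parts smaller than $k$, but it has negative coefficients. We first show that a background absorbs linearly many copies of it.

**Lemma 10.** There are constants $c\in(0,1]$, $K\ge1$ and $\lambda_0$ with the following property. Let $\lambda\ge\max\{d,\lambda_0\}$, and let $0\le r\le c\lambda$ be an integer. Then some random partition $\mathbf f$, of size at most $K\lambda$ and with all parts smaller than $k$, satisfies
$$\|e^{\lambda H_k}U^r-\mathbb E\,S_{\mathbf f}\|_{K\lambda}\le e^{-c\lambda}.$$

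*Proof.* Identify $x\in\mathbb Z_{\ge0}^{k-1}$ with the partition that has $x_j$ parts equal to $j$. Thus $|x|=\sum_j jx_j$. We have $e^{\lambda H_k}U^r=\sum_x\pi_r(x)S_x$, where
$$\sum_x\pi_r(x)\,y^x=e^{\lambda\sum_j(y_j-1)}\Big(1+\sum_ju_j(y_j-1)\Big)^r.$$
The signed measure $\pi_r$ has total mass $1$, and $\pi_0$ is a product of Poisson distributions.

Let $\mathbf e_j$ be the $j$-th unit vector. Multiplying and differentiating the generating function give
$$\pi_{r+1}(x)=\pi_r(x)+\sum_ju_j\big(\pi_r(x-\mathbf e_j)-\pi_r(x)\big),\tag{11}$$
$$x_j\pi_r(x)=\lambda\pi_r(x-\mathbf e_j)+ru_j\pi_{r-1}(x-\mathbf e_j).\tag{12}$$
The last term of (12) is absent when $r=0$.

*Positivity near the mean.* Put $\alpha=4^{-k-2}$ and
$$Q_r=\{x:\max_j|x_j-\lambda|\le\alpha\lambda-r\}.$$
We claim that on $Q_r$ we have $\pi_r>0$ and, if $r\ge1$, also $0<\pi_{r-1}\le2\pi_r$. This is clear for $r=0$.

Assume the claim for $r$, and let $x\in Q_{r+1}$. Then $r\le\alpha\lambda$, and both $x$ and $x-\mathbf e_j$ lie in $Q_r$. By (12),
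$$x_j\pi_r(x)=(\lambda+\xi)\,\pi_r(x-\mathbf e_j)\qquad\text{with }|\xi|\le2^{k+1}\alpha\lambda\le\lambda/2.$$
Consequently,
$$\Big|\frac{\pi_r(x-\mathbf e_j)}{\pi_r(x)}-1\Big|=\Big|\frac{x_j}{\lambda+\xi}-1\Big|\le2^{k+3}\alpha=2^{-k-1}.$$
Since $\sum_j|u_j|\le2^k$, equation (11) gives $\pi_{r+1}(x)\ge\pi_r(x)/2>0$. This proves the claim.

*The tail.* Let $r\le\alpha\lambda/4$ and $Q=\{x:\max_j|x_j-\lambda|\le\alpha\lambda/2\}$. Then $Q\subseteq Q_r$. Put
$$\tau=\sum_{x\notin Q}|\pi_r(x)|\,e^{4|x|/K}.$$
The measure $\pi_r$ is the convolution of $\pi_0$ with a signed measure of total variation at most $2^{kr}$ that adds at most $r$ parts. By the Chernoff bound,
$$\Pr_{x\sim\pi_0}\Big[\max_j|x_j-\lambda|>\alpha\lambda/4\Big]\le2ke^{-\alpha^2\lambda/48}.$$
The Cauchy–Schwarz inequality therefore gives
$$\tau\le\big(2^ke^{4k/K}\big)^r\exp\Big(\frac{k\lambda}2\big(e^{8k/K}-1\big)\Big)\sqrt{2k}\;e^{-\alpha^2\lambda/96}.$$
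Choose $K\ge k^2$ large, then $c\le\alpha/4$ small, and then $\lambda_0$ large. We obtain $\tau\le e^{-c\lambda}/2$ for all $r\le c\lambda$.

Let $\mathbf f$ have distribution $\pi_r|_Q/\pi_r(Q)$. Its size is at most $k^2\lambda$. If $|F|\le1$ up to size $K\lambda$, then $|F(x)|\le e^{4|x|/K}$, by Lemma 7(a) and $d\le\lambda$. Hence
$$\Big|\sum_x\pi_r(x)F(x)-\mathbb EF(\mathbf f)\Big|\le\tau+|\pi_r(Q)-1|\le2\tau.\qquad∎$$

### Reduction to one variable

Put $n=N/K_0$, where $K_0=C+2bK+k$. Put $m=\lfloor cn\rfloor$, with $c$ from Lemma 10. We will choose $\gamma$ sufficiently small. The hypothesis $1\le t\le\gamma N$ then ensures $n\ge\lambda_0$ and $\gamma N\le m$.

We may assume $L\le\gamma N$. Indeed, the theorem at $L=\gamma N$ gives a bound of $\Omega(N)$, which covers all larger $L\le N$.

Let $p$ be a polynomial of degree $d$ that $\varepsilon$-approximates $\mathrm{Col}^{k,t}_{N,R}$. Since $\varepsilon<1$, we have $d\ge1$. If $d>n$ we are done, so assume $d\le n$. Define
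$$\kappa=D_k^2/n=n\,(d/n)^{1/\beta}.$$
Then $d=n^{1-\beta}\kappa^\beta$, so it suffices to prove
$$\kappa=\Omega\Big(\frac{L(1+L)}{t+L}\Big).\tag{13}$$

Take $F$ from Lemma 6, so that $|F|\le2$ up to size $N$. Define
$$g(i)=\big(B^2U^{m-i}S_k^iF\big)(\varnothing),\qquad 0\le i\le m.$$
Apply Lemma 10 with $\lambda=2bn$, together with (2) and $\|S_k^i\|_{kn}\le1$. This shows that $g(i)$ is within $\xi:=2e^{-cn}$ of an average of values $F(f)$. Each such $f$ has size at most $N$, has exactly $i$ parts equal to $k$, and has no larger part. Therefore
$$g(0)\ge1-\varepsilon-\xi,\qquad |g(i)+1|\le\varepsilon+\xi\ \ (t\le i\le m),\qquad |g(i)|\le4\ \ (0\le i\le m).\tag{14}$$

For $s\ge1$ and $i+s\le m$, the $s$-th forward difference of $g$ is
$$\nabla^sg(i)=\big(B\Delta_k^s\cdot BU^{m-i-s}\cdot S_k^i\,F\big)(\varnothing).$$
Lemma 10 with $\lambda=bn$ gives $\|BU^{m-i-s}\|_{bKn}\le2$. By (2) and (10), with $C'=4C$,
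$$|\nabla^sg(i)|\le\big(C'W_k(s)/n\big)^s.\tag{15}$$

### The case L ≤ 10

We have $W_k(1)/n\le2\kappa$. So (14) and (15) give
$$2(1-\varepsilon)\le g(0)-g(t)+2\xi\le2C't\kappa+2\xi.$$
Since $d\ge1$ and $1/\beta<4$, we have $\kappa\ge n^{-3}$, and hence $\xi=O(\kappa)$. It follows that $\kappa=\Omega((1-\varepsilon)/t)$. Finally, $1-\varepsilon\ge L/(1+L)$, which proves (13) in this case.

### The case 10 < L ≤ γN

Consider the Bernstein polynomial
$$G(z)=\sum_{i=0}^m\binom miz^i(1-z)^{m-i}\big(g(i)+1\big)=g(0)+1+\sum_{s=1}^m\binom ms\nabla^sg(0)\,z^s.$$
Use (15), together with $\binom ms\le(em/s)^s$, $\ W_k(s)/n\le\kappa/s+s/n$, and $m\le n$. The $s$-th term then has modulus at most
$$\Big(\frac{2eC'm\kappa|z|}{s^2}\Big)^s+\big(2eC'|z|\big)^s.$$
Since $\sum_{s\ge1}(a/s^2)^s\le e^{2\sqrt a}$ for $a\ge0$, we obtain
$$|G(z)|\le8\exp\Big(2\sqrt{2eC'm\kappa|z|}\Big)\qquad\text{for complex }|z|\le\frac1{4eC'}.\tag{16}$$

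Put $z_0=8(t+L)/m$. For $\gamma$ small enough, $17z_0\le1/(4eC')$ and $\xi\le2\varepsilon$.

For real $z\in[z_0,17z_0]$, the Chernoff bound gives $\Pr[\mathrm{Bin}(m,z)<t]\le e^{-mz/8}\le\varepsilon$. By (14), it follows that $|G(z)|\le3\varepsilon+5\varepsilon=8\varepsilon$ on this interval. On the disc $|z-z_0|\le16z_0$, inequality (16) gives $|G(z)|\le8e^{C''\sqrt{\kappa(t+L)}}$ for a constant $C''$.

Apply Lemma 5 to $w\mapsto G(z_0+16z_0w)$ at $w=-1/16$. Since $G(0)\ge2-3\varepsilon\ge1$, we get
$$1\le8\exp\Big(-\frac L2+\frac{C''}2\sqrt{\kappa(t+L)}\Big).$$
As $L>10$, this forces $C''\sqrt{\kappa(t+L)}\ge L/2$. This proves (13), and with it Theorem 1. ∎

## 6. Proof of Theorem 3

We may assume $R\le N$. Let $L=\ln(1/\varepsilon)$, and let $p$ be an $\varepsilon$-approximation of degree $d$.

Fix $k-1$ entries to the symbol $1$, and restrict the others to $\{1,\bot\}$. This gives OR on $N-k+1$ bits. The $\varepsilon$-approximate degree of OR on $M$ bits is $\Theta(\min\{M,\sqrt{ML}\})$ [7, 8]. Hence $d=\Omega(\sqrt{NL})$.

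This proves the theorem when $L\ge c_0R$, for any fixed $c_0>0$. So assume $L<c_0R$, with $c_0$ small. In particular, $R$ is large.

Average $p$ over permutations of the positions, and eliminate the indicators of $\bot$. Then
$$p(x)=\sum_J\hat p(x_J),$$
where $J$ ranges over sets of at most $d$ nonblank positions. The coefficient $\hat p(x_J)$ depends only on the multiset of symbols in $x_J$.

We bound these coefficients. Fix $y_1,\dots,y_s\in[R]$ with $1\le s\le N$, and take $s$ disjoint groups of $\ell=\lfloor N/s\rfloor$ positions. Independently set each position of group $i$ to $y_i$ with probability $z_i$, and leave everything else blank.

The expectation of $p$ is a polynomial in $z$ of degree at most $d$, bounded by $2$ on $[0,1]^s$. Its coefficient of $z_1\cdots z_s$ is $\ell^s\hat p(y_1,\dots,y_s)$. Lemma 4(b) gives
$$|\hat p(y_1,\dots,y_s)|\le2\Big(\frac{30d^2}{Ns}\Big)^s.$$

Now restrict to inputs whose first $R$ entries are nonblank and whose other entries are blank. If $s\ge19d\sqrt{R/N}$, the terms with $|J|=s$ contribute at most
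$$2\binom Rs\Big(\frac{30d^2}{Ns}\Big)^s\le2\Big(\frac{82d^2R}{Ns^2}\Big)^s\le2\cdot4^{-s}.$$
Delete all terms with $|J|>r:=19d\sqrt{R/N}+2L$. This changes the value by at most $\frac83\,4^{-r}\le\varepsilon$. What remains has degree at most $r$ and $2\varepsilon$-approximates $\mathrm{DIST}^k_{R,R}$.

Since $\ln(1/(2\varepsilon))\ge L/3$, Theorem 1 with $t=1$ gives
$$19d\sqrt{R/N}+2L\ge cR^{1-\beta}(L/3)^\beta.$$
For $c_0$ small enough, $2L$ is at most half of the right side. Hence $d=\Omega\big(\sqrt N\,R^{1/2-\beta}L^\beta\big)$. Together with $d=\Omega(\sqrt{NL})$, this matches (1). ∎
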